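\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*),itemsep=0pt,parsep=0pt}

\def\AA{\mathbb{A}}
\def\FF{\mathbb{F}}
\def\GG{\mathbb{G}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\Fp{\mathbb{F}_p}
\def\Fq{\mathbb{F}_q}
\def\Qp{\mathbb{Q}_p}
\def\Zp{\mathbb{Z}_p}
\def\Qpbar{\overline{\mathbb{Q}}_p}
\def\Zpbar{\overline{\mathbb{Z}}_p}
\def\OK{\mathcal{O}_K}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\cY{\mathcal{Y}}
\def\bX{\mathbf{X}}
\def\fM{\mathfrak{M}}
\def\fn{\mathfrak{n}}
\def\eqdef{\overset{\mathrm{def}}{=}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
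\DeclareMathOperator{\diag}{diag}
\newcommand{\ang}[1]{\langle#1\rangle}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\title{Supersingular Hecke modules and admissible representations of $\GL_n(K)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\Qp$ and $\cH$ the pro-$p$ Iwahori--Hecke algebra of $\GL_n(K)$ over $\overline{\FF}_p$. Abe, Henniart, Herzig and Vign\'eras asked whether a supersingular $\cH$-module always gives rise to a nonzero smooth representation. Assuming that the residue field of $K$ is not $\Fp$, we prove for all $n$ that every generic simple supersingular $\cH$-module embeds into the pro-$p$ Iwahori invariants of an irreducible admissible representation. The genericity condition is explicit, and $K$ may be ramified. The case $n=2$ is due to Pa\v{s}k\=unas. The assumption on the residue field cannot be removed: for $\GL_3(\Qp)$ with $p\geq11$, the conclusion holds for exactly half of the regular modules.
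\end{abstract}

\tableofcontents

\section{Introduction}\label{Sec intro}

Fix a prime $p$ and put $\FF\eqdef\overline{\FF}_p$. The smooth $\FF$-representations of $\GL_2(\Qp)$ are closely tied to modules over the pro-$p$ Iwahori--Hecke algebra. Indeed, Ollivier (\cite{Oll09}) showed for $\GL_2(\Qp)/p^{\ZZ}$ that these modules form a category equivalent to that of the representations generated by their pro-$p$ Iwahori invariants.

For $\GL_n(K)$, with $K$ any finite extension of $\Qp$, the Hecke side is still well understood. The simple supersingular modules are classified (\cite{Vig05}, \cite{Oll10}), and Gro\ss e-Kl\"onne (\cite{GK20}) attaches Galois representations to them. But the equivalence of categories fails in general (\cite{Oll09}, \cite{Koz26}), and it is not clear which of these modules come from representations of the group at all.

\medskip

We now make this precise. Let $n\geq2$ and $G\eqdef\GL_n(K)$. Let $I$ be the standard Iwahori subgroup and $I_1$ its pro-$p$ Sylow subgroup. We put $\bX\eqdef\cInd_{I_1}^G\FF$ and $\cH\eqdef\End_G(\bX)$. For a smooth representation $\pi$ of $G$, the space $\pi^{I_1}=\Hom_G(\bX,\pi)$ is a right $\cH$-module, and for any right $\cH$-module $M$ we have
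\[
\Hom_G(M\otimes_{\cH}\bX,\pi)=\Hom_{\cH}(M,\pi^{I_1}).
\]
So a simple module $M$ embeds into some $\pi^{I_1}$ if and only if $M\otimes_{\cH}\bX\neq0$. In \cite[Question~13]{AHHV17}, Abe-Henniart-Herzig-Vign\'eras asked whether $M\otimes_{\cH}\bX\neq0$ when $M$ is supersingular.

For $n=2$, Pa\v{s}k\=unas (\cite{Pas04}) embedded each simple supersingular module into the invariants of an irreducible admissible representation. His construction uses the fact that the building is a tree. For arbitrary $n$, Herzig-Kozio\l-Vign\'eras (\cite{HKV20}) proved that irreducible admissible supersingular representations exist. Hence some supersingular modules occur, but their argument does not allow one to prescribe the module.

\medskip

Let $e$ be the ramification index of $K$ and $\Fq$ its residue field, with $q=p^f$. We fix an embedding $\sigma_0:\Fq\hookrightarrow\FF$. An element $a=(a_1,\ldots,a_n)\in(\ZZ/(q-1))^n$ defines a character $\chi_a(t)\eqdef\prod_i\sigma_0(t_i)^{a_i}$ of $I/I_1=(\Fq^\times)^n$. We call $a$ \emph{regular} if its entries are distinct. The simple supersingular modules that involve a regular character are the $n$-dimensional modules $M(a,z)$, with $a$ regular and $z\in\FF^\times$, recalled in \S\ref{Sec Hecke}. We write $\|x\|$ for the distance from $x$ to $\ZZ$, and consider the following conditions:
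\begin{enumerate}
\item $f\geq2$;
\item $a$ is \emph{generic}: there are three consecutive integers $j$ such that
\begin{equation}\label{Eq generic}
\left\|\frac{p^j(a_i-a_{i'})}{q-1}\right\|\geq\frac{e(n-1)+1}{p-1}\quad\text{for all}~i\neq i'.
\end{equation}
\end{enumerate}
A generic $a$ is regular. For fixed $n$ and $e$, the proportion of $a$ that are not generic is $O(1/p)$, uniformly in $f$. We prove:

\begin{theorem}[\S\ref{Sec proof}]\label{Thm main}
Assume (i) and (ii), and let $z\in\FF^\times$. Then there is an irreducible admissible supersingular representation $\pi$ of $\GL_n(K)$ with an embedding of $\cH$-modules
\[
M(a,z)\hookrightarrow\pi^{I_1}.
\]
In particular, $M\otimes_{\cH}\bX\neq0$ for every $\cH$-module $M$ that has $M(a,z)$ as a quotient.
\end{theorem}

Condition (i) is essential, even for generic modules. For $K=\Qp$, $n=3$ and $a$ regular, we define $r_0,r_1,r_2\in\{1,\ldots,p-2\}$ by
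\begin{equation}\label{Eq rl}
r_0\equiv a_3-a_1,\qquad r_1\equiv a_1-a_2,\qquad r_2\equiv a_2-a_3\pmod{p-1}.
\end{equation}
Their sum is $p-1$ or $2(p-1)$, and $a\mapsto-a$ exchanges the two cases.

\begin{theorem}[Appendix \ref{Sec app}]\label{Thm Qp}
Let $K=\Qp$, $n=3$, $p\geq11$, and let $a$ be regular. If $r_0+r_1+r_2=2(p-1)$, then the conclusion of Theorem \ref{Thm main} holds. Otherwise $M(a,z)\otimes_{\cH}\bX=0$.
\end{theorem}

As in \cite{HKV20}, we obtain the representation in Theorem \ref{Thm main} from automorphic forms on a definite unitary group, starting from an automorphic induction. There the residual Galois representation is made irreducible at $p$. Here we make it a direct sum of characters, which lift to characters whose Hodge--Tate weights are in opposite orders above two embeddings of $\Fq$. Suppose that the Hecke operator of a simple reflection acts nontrivially on the $\chi_a$-eigenspace. Then the same residual representation has, up to semisimplification, a lift of a second tame type. In the Kisin module of this lift, the valuations of Frobenius at the two embeddings are moved by positive multiples of one and the same root. Since the orders are opposite, one of the two moves violates the Hodge bound.

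Excluding weights by comparing tame types is the method of \cite{Gee11}, \cite{EGH13} and \cite{LLHL19}. We need only a simple case of it, which we prove directly in order to allow ramification. For $n=2$ and $K$ unramified, the vanishing of Hecke operators that we exploit can be seen in the diagrams of \cite{BP12}.

We do not settle the non-generic case, nor the case $f=1$ beyond Theorem \ref{Thm Qp}.

\subsection*{Organization of the article}

In \S\ref{Sec Hecke}, we reduce the theorem to the vanishing of certain $I$-eigenspaces in a representation that is injective over $\GL_n(\OK)$. In \S\ref{Sec Kisin}, we prove the Galois counterpart of this vanishing. In \S\ref{Sec global}, we construct the representation, and in \S\ref{Sec proof} we deduce Theorem \ref{Thm main}. Appendix \ref{Sec app} treats $\GL_3(\Qp)$.

\subsection*{Notation}

Let $\OK$ be the ring of integers of $K$ and $\varpi$ a uniformizer. The group $I$ consists of the matrices in $\GL_n(\OK)$ that are upper triangular modulo $\varpi$. For a representation $\pi$ of $G$, we denote by $\pi[a]$ the subspace on which $I$ acts by $\chi_a$.

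We identify $\FF$ with the residue field of $\Qpbar$, and a tilde denotes a Teichm\"uller lift. Let $L\eqdef K(\varpi_L)$ with $\varpi_L^{q-1}=\varpi$, and $\Delta\eqdef\Gal(L/K)$. Let $\omega:\Delta\to\FF^\times$ send $g$ to the image of $g(\varpi_L)/\varpi_L$ under $\sigma_0$. We also view $\omega$ as a character of the absolute Galois group $G_K$. The Artin map sends uniformizers to geometric Frobenius elements, and the cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$.

We put $h\eqdef e(n-1)$. For $j\in\ZZ/f$ and $c\in\ZZ/(q-1)$, we put
\[
\ang{c}_j\eqdef\frac{p^jc}{q-1}\in\RR/\ZZ,
\]
and we apply this to tuples entrywise. Changing $\sigma_0$ multiplies $a$ by a power of $p$. So for generic $a$ we may and do assume that \eqref{Eq generic} holds for $j=0,1,2$.

Finally, $\Sym^m$ is the $m$-th symmetric power of the standard representation $\FF X\oplus\FF Y$ of $\GL_2(\Fq)$, with highest weight vector $X^m$.

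\section{Supersingular Hecke modules}\label{Sec Hecke}

In this section, we recall the modules $M(a,z)$ and give a criterion for them to occur in a given representation, see Lemma \ref{Lem vector} and Proposition \ref{Prop criterion}.

For $g\in G$, the operator $T_g\in\cH$ acts on $\pi^{I_1}$ by $vT_g=\sum_{x\in I_1\backslash I_1gI_1}x^{-1}v$. Let $s_1,\ldots,s_{n-1}$ be the permutation matrices of the simple transpositions, and put
\[
\gamma\eqdef\begin{pmatrix}0&1_{n-1}\\\varpi&0\end{pmatrix},\qquad s_0\eqdef\gamma s_1\gamma^{-1}.
\]
The element $\gamma$ normalizes $I_1$, and $\gamma^n=\varpi$. Conjugation by $T_\gamma$ permutes $T_{s_0},\ldots,T_{s_{n-1}}$ cyclically. The algebra $\cH$ is generated by these operators, $T_\gamma^{\pm1}$, and the $T_t$ for $t\in I/I_1$.

For $a$ regular and $z\in\FF^\times$, the module $M(a,z)$ has a basis $v,vT_\gamma,\ldots,vT_\gamma^{n-1}$ with
\[
vT_t=\chi_a(t)^{-1}v,\qquad vT_\gamma^n=zv,
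\]
and all the $T_{s_l}$ act on it by zero. It is simple, because $T_\gamma$ permutes transitively $n$ eigenlines with distinct characters. By \cite[Thm.~7.3]{Oll10}, every simple supersingular module involving a regular character is of this form.

\begin{lemma}\label{Lem vector}
Let $a$ be regular and $\Pi$ an admissible representation of $G$. Suppose that some nonzero vector of $\Pi[a]$ is killed by $T_{s_0},\ldots,T_{s_{n-1}}$. Then for all $z\in\FF^\times$, the module $M(a,z)$ embeds into $\pi^{I_1}$ for some irreducible admissible supersingular $\pi$.
\end{lemma}

\begin{proof}
The vectors of $\Pi[a]$ killed by all the $T_{s_l}$ form a finite-dimensional space stable under the center. Let $v$ be an eigenvector of $\varpi$ in this space. After an unramified twist of $\Pi$, we have $v\cH\cong M(a,z)$. Let $\pi$ be an irreducible quotient of the representation generated by $v$. It is admissible, since quotients of admissible representations are admissible when $K$ has characteristic $0$ (\cite{Hen09}). The image of $v$ in $\pi$ is nonzero, so $M(a,z)\hookrightarrow\pi^{I_1}$. Then $\pi$ is supersingular by \cite[Thm.~5.3]{OV18}.
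\end{proof}

For $0\leq l\leq n-1$, let $P_l$ be the parahoric subgroup generated by $I$ and $s_l$. Its reductive quotient is $\GL_2(\Fq)\times(\Fq^\times)^{n-2}$. For $l\geq1$ and $c$ regular, let $\sigma_l(c)$ be the unique irreducible representation of $P_l$ such that $I$ acts on $\sigma_l(c)^{I_1}$ by $\chi_c$. We use two standard facts about $\GL_2(\Fq)$ (see \cite[\S7]{CL76} and \cite[\S2]{BP12}). First, $\Ind_I^{P_l}\chi_c$ and $\Ind_I^{P_l}\chi_{s_lc}$ have the same Jordan--H\"older factors. Second, the intertwining operator from the former to the latter has image $\sigma_l(c)$, so that
\begin{equation}\label{Eq CL}
\text{for}~v\in\pi[s_lc],~\text{the vector}~vT_{s_l}~\text{is zero or generates}~\sigma_l(c)~\text{under}~P_l.
\end{equation}

\begin{definition}\label{Def swap}
Let $f\geq2$, let $a$ be regular, and let $i\neq i'$. Let $d$ be the coefficient of $p^{f-2}$ in the base $p$ expansion of the representative of $a_i-a_{i'}$ in $\{1,\ldots,q-2\}$. We define
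\[
a^{(i,i')}\eqdef a-dp^{f-2}\alpha_{i,i'},
\]
where $\alpha_{i,i'}\in\ZZ^n$ has entry $1$ at $i$, entry $-1$ at $i'$, and $0$ elsewhere.
\end{definition}

\begin{lemma}\label{Lem JH}
Let $f\geq2$, let $c$ be generic, and let $1\leq l\leq n-1$. Then $\sigma_l(c)$ is a Jordan--H\"older factor of $\Ind_I^{P_l}\chi_{c'}$ for $c'=c^{(l+1,l)}$.
\end{lemma}

\begin{proof}
We may ignore the factor $(\Fq^\times)^{n-2}$. Write $c_{l+1}-c_l\equiv\sum_{\mu=0}^{f-1}d_\mu p^\mu$ with $0\leq d_\mu\leq p-1$. Put $k_\mu\eqdef p-1-d_\mu$, $m\eqdef f-2$ and $d\eqdef d_m$. Then
\[
\sigma_l(c)=\sigma\otimes{\det}^{c_{l+1}},\qquad\sigma\eqdef\bigotimes_{\mu=0}^{f-1}(\Sym^{k_\mu})^{(\mu)},
\]
where $(\mu)$ denotes the $\mu$-th Frobenius twist. By \eqref{Eq generic} for $j=0,1$, we have $d_{f-1}\geq1$ and $d\geq1$. Since $k_m+2d=p+d-1$ and $k_{f-1}\leq p-2$, the integer $k\eqdef\sum_\mu k_\mu p^\mu+2dp^m$ is at most $q-1$. Evaluation at $\Fq$-points therefore embeds $\Sym^k\otimes\det^{c_{l+1}-dp^m}$ into $\Ind_I^{P_l}\chi_{s_lc'}$. It remains to show that $\sigma\otimes\det^{dp^m}$ is a subquotient of $\Sym^k$.

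Let $V\subseteq\Sym^k$ be the span of the products $\prod_\mu Q_\mu(X^{p^\mu},Y^{p^\mu})$ with $Q_m\in\Sym^{p+d-1}$ and $Q_\mu\in\Sym^{k_\mu}$ for $\mu\neq m$. Let $V'$ be the span of those products for which $Q_m$ lies in $X^p\Sym^{d-1}+Y^p\Sym^{d-1}$. The quotient of $\Sym^{p+d-1}$ by this last subspace is $\Sym^{k_m}\otimes\det^d$. Hence $V/V'$ is a quotient of the irreducible representation $\sigma\otimes\det^{dp^m}$. It is nonzero: the monomial of degree $(p-1)p^m$ in $X$ belongs to $V$, whereas for the monomials in $V'$ the $m$-th digit of the degree in $X$ is at most $d-1<p-1$.
\end{proof}

\begin{proposition}\label{Prop criterion}
Let $f\geq2$ and let $a$ be generic. Let $\Pi$ be a smooth representation of $G$ that is injective as a smooth representation of $\GL_n(\OK)$. Suppose that $\Pi[c']=0$ whenever $c'$ is a permutation of some $a^{(i,i')}$. Then $T_{s_0},\ldots,T_{s_{n-1}}$ kill $\Pi[a]$.
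\end{proposition}

\begin{proof}
Let $c$ be a permutation of $a$ and $1\leq l\leq n-1$. If $T_{s_l}$ does not kill $\Pi[s_lc]$, then $\Hom_{P_l}(\sigma_l(c),\Pi)\neq0$ by \eqref{Eq CL}. The functor $\Hom_{P_l}(-,\Pi)$ is exact, so Lemma \ref{Lem JH} and Frobenius reciprocity give $\Pi[c^{(l+1,l)}]\neq0$. But $c^{(l+1,l)}$ is a permutation of some $a^{(i,i')}$, contrary to the hypothesis. Thus $T_{s_1},\ldots,T_{s_{n-1}}$ kill $\bigoplus_{c\in S_na}\Pi[c]$. As this space is stable under $T_\gamma^{\pm1}$, it is also killed by $T_{s_0}$.
\end{proof}

\section{Kisin modules with descent data}\label{Sec Kisin}

In this section, we attach to $a$ a direct sum of characters of the inertia group, and show that it has no lift of type $a^{(i,i')}$. This is Proposition \ref{Prop elimination}.

\begin{definition}\label{Def liftable}
Let $b,c\in(\ZZ/(q-1))^n$. We say that $b$ is \emph{$c$-liftable} if there is a potentially semistable representation $\rho:G_K\to\GL_n(\Qpbar)$ such that:
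\begin{enumerate}
\item $\rho$ has Hodge--Tate weights $0,1,\ldots,n-1$ at every embedding $K\hookrightarrow\Qpbar$;
\item $\rho$ has inertial type $\bigoplus_i\widetilde{\omega}^{c_i}$;
\item the semisimplified reduction of $\rho$ is a direct sum of characters, whose restrictions to inertia are $\omega^{b_1},\ldots,\omega^{b_n}$.
\end{enumerate}
\end{definition}

This property is unchanged when the entries of $c$ are permuted.

\begin{lemma}\label{Lem Kisin}
Suppose that $b$ is $c$-liftable. Then there are vectors $y_j\in[0,h/(p-1)]^n$, for $j\in\ZZ/f$, with the following properties:
\begin{enumerate}
\item the element $\ang{b}_j-y_j$ of $(\RR/\ZZ)^n$ is a permutation of $\ang{c}_j$;
\item the vector $t_j\eqdef py_j-y_{j+1}$ satisfies $\sum_{i\in J}t_{j,i}\geq e\binom{|J|}{2}$ for all $J\subseteq\{1,\ldots,n\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho$ be as in Definition \ref{Def liftable}. It is semistable over $L$. Let $\cO$ be the ring of integers of a large finite extension of $\Qp$, and $T$ a stable $\cO$-lattice in $\rho$. Fix compatible $p$-power roots of $\varpi_L$, and let $K_\infty$ be generated over $K$ by their $(q-1)$-th powers. Then $\Gal(LK_\infty/K_\infty)=\Delta$.

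By \cite{Kis06} (see \cite[\S5]{CL18} for coefficients and descent data), $T$ has a contravariant Kisin module $\fM=\bigoplus_{j\in\ZZ/f}\fM_j$, where $W(\Fq)$ acts on $\fM_j$ through the lift of $\sigma_0^{p^{-j}}$. It has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\fM_j$ is free of rank $n$ over $\cO[\![u]\!]$. It has an action of $\Delta$, semilinear for $g(u)=\widetilde{\omega}(g)^{p^{-j}}u$, and $\fM_j/u\fM_j\cong\bigoplus_i\widetilde{\omega}^{-c_i}$.
\item There are $\Delta$-equivariant maps $\varphi:\fM_j\to\fM_{j+1}$, semilinear for $u\mapsto u^p$. The cokernel of the linearization is killed by a power of a separable distinguished polynomial $E_j$ of degree $e(q-1)$. At each root of $E_j$, its elementary divisors have exponents $0,1,\ldots,n-1$.
\item Let $\overline{\fM}\eqdef\fM\otimes_{\cO[\![u]\!]}\FF[\![u]\!]$. Then $\overline{\fM}[1/u]$ is the \'etale $\varphi$-module with descent data attached to $(T\otimes_{\cO}\FF)|_{G_{K_\infty}}$ by Fontaine's exact contravariant functor.
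\end{enumerate}
By (b), every $m\times m$ minor of $\varphi:\fM_j\to\fM_{j+1}$ is divisible by $E_j^{\binom m2}$, and the determinant is a unit times $E_j^{\binom n2}$. So on $\overline{\fM}$ the $m\times m$ minors have $u$-adic valuation at least $(q-1)e\binom m2$, with equality for $m=n$.

By (c), $\overline{\fM}[1/u]$ has a complete flag stable under $\varphi$ and $\Delta$. The graded piece corresponding to $\omega^{b_i}$ comes from a character that is unramified over $L$. It therefore has a basis $(v_{j,i})_j$ such that $\varphi(v_{j,i})\in\FF^\times v_{j+1,i}$ and $\Delta$ acts on $v_{j,i}$ by $\omega^{-b_i}$. We intersect the flag with $\overline{\fM}$. The resulting graded pieces have bases
\[
v'_{j,i}=u^{(q-1)y_{j,i}}v_{j,i},\qquad y_{j,i}\in\tfrac{1}{q-1}\ZZ,
\]
and this defines the vectors $y_j$.

The group $\Delta$ acts on $v'_{j,i}$ by $\omega^{-c_{j,i}}$, where $c_{j,i}=b_i-p^{-j}(q-1)y_{j,i}$. Thus $\ang{c_{j,i}}_j=\ang{b_i}_j-y_{j,i}$. By (a), the tuple $(c_{j,i})_i$ is a permutation of $c$, which gives (i).

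We have $\varphi(v'_{j,i})\in\FF^\times u^{(q-1)t_{j,i}}v'_{j+1,i}$. In bases adapted to the flag the matrix of $\varphi$ is triangular, so its principal minor indexed by $J$ has valuation $(q-1)\sum_{i\in J}t_{j,i}$. This gives (ii), with equality for $|J|=n$. Taking $|J|=1$ and $|J|=n-1$, we get $0\leq t_{j,i}\leq h$. Hence $y_j=\sum_{m\geq0}p^{-m-1}t_{j+m}$ lies in $[0,h/(p-1)]^n$.
\end{proof}

For the rest of this section we assume $f\geq2$. For $j\in\ZZ/f$, we put
\[
\nu_j\eqdef\begin{cases}e\cdot(0,1,\ldots,n-1)&\text{if}~j=1\\e\cdot(n-1,\ldots,1,0)&\text{if}~j\neq1,\end{cases}
\]
and we define
\begin{equation}\label{Eq b}
b(a)\eqdef a+\sum_{j=0}^{f-1}p^{f-1-j}\nu_j.
\end{equation}
The vectors $x_j\eqdef\sum_{m\geq0}p^{-m-1}\nu_{j+m}$ lie in $[0,h/(p-1)]^n$ and satisfy
\begin{equation}\label{Eq xj}
px_j-x_{j+1}=\nu_j,\qquad\ang{b(a)}_j=\ang{a}_j+x_j.
\end{equation}

\begin{proposition}\label{Prop elimination}
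Let $a$ be generic and $i\neq i'$. Then $b(a)$ is not $a^{(i,i')}$-liftable.
\end{proposition}

\begin{proof}
Write $\alpha=\alpha_{i,i'}$ and $c=a^{(i,i')}=a-dp^{f-2}\alpha$. Assume that $b(a)$ is $c$-liftable, and let $y_j$ and $t_j$ be given by Lemma \ref{Lem Kisin}.

\medskip
\noindent\textbf{Step 1.} We compare $\ang{c}_j$ with $\ang{a}_j$ for $j=0,1,2$.

Let $D_j\in(0,1)$ represent $\ang{a_i-a_{i'}}_j$. The base $p$ expansion of $(q-1)D_j$ is a cyclic shift of that of $a_i-a_{i'}$. The digit $d$ is in the highest position for $j=1$ and in the lowest position for $j=2$. Hence $pD_1=d+D_2$ and $D_2\geq d/(q-1)$. Put
\[
\delta_0\eqdef\frac{dp^{f-2}}{q-1},\qquad\delta_2\eqdef\frac{d}{q-1},\qquad\delta_1\eqdef D_1-p\delta_0=\frac{D_2-\delta_2}{p}.
\]
All three numbers lie in $[0,1/p)$, and $\delta_0=\delta_2$ if $f=2$. For $j=0,2$ we have $\ang{c}_j=\ang{a}_j-\delta_j\alpha$. For $j=1$ we have $\ang{c}_1=\ang{a}_1-(D_1-\delta_1)\alpha$, which becomes $\ang{a}_1-\delta_1\alpha$ when the entries $i$ and $i'$ are exchanged. So in all three cases,
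\begin{equation}\label{Eq perm}
\ang{c}_j~\text{is a permutation of}~\ang{a}_j-\delta_j\alpha.
\end{equation}

\medskip
\noindent\textbf{Step 2.} We show that $y_j=x_j+\delta_j\alpha$ for $j=0,1,2$.

Let $1\leq l\leq n$. By Lemma \ref{Lem Kisin}(i), \eqref{Eq xj} and \eqref{Eq perm}, there is an index $l'$ such that
\[
\ang{a_l-a_{l'}}_j\equiv y_{j,l}-x_{j,l}-\delta_j\alpha_{l'}\pmod{\ZZ},
\]
where $\alpha_{l'}$ is the entry of $\alpha$ at $l'$. The right-hand side has absolute value less than $(h+1)/(p-1)$. So $l'=l$ by \eqref{Eq generic}, and the right-hand side is an integer. It must be zero, since \eqref{Eq generic} also implies $(h+1)/(p-1)\leq1/2$.

\medskip
\noindent\textbf{Step 3.} We derive a contradiction.

By Step 2 and \eqref{Eq xj}, we have $t_j=\nu_j+(p\delta_j-\delta_{j+1})\alpha$ for $j=0,1$, that is,
\[
t_0=\nu_0+(D_1-2\delta_1)\alpha,\qquad t_1=\nu_1+(D_2-2\delta_2)\alpha.
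\]
Both coefficients of $\alpha$ are positive, since $D_1,D_2\geq2/(p-1)$ by \eqref{Eq generic}. The entries of $\nu_0$ and $\nu_1$ are in opposite orders, so $\nu_{j,i}>\nu_{j,i'}$ for one $j\in\{0,1\}$. For this $j$, let $J\eqdef\{l:\nu_{j,l}\leq\nu_{j,i'}\}$. Then $i'\in J$ and $i\notin J$, hence
\[
\sum_{l\in J}t_{j,l}<\sum_{l\in J}\nu_{j,l}=e\binom{|J|}{2}.
\]
This contradicts Lemma \ref{Lem Kisin}(ii).
\end{proof}

\section{The representation \texorpdfstring{$\Pi(a)$}{Pi(a)}}\label{Sec global}

In this section, we construct an admissible representation $\Pi(a)$ of $G$ whose $I$-eigenspaces are controlled by the lifts of $b(a)$. Its properties are listed in Proposition \ref{Prop global}.

We begin with a setup that makes sense for any $K$. Choose a CM field $F$, with maximal totally real subfield $F^+$, such that:
\begin{enumerate}
\item $[F^+:\QQ]$ is even, and $F/F^+$ is unramified at all finite places;
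\item all places of $F^+$ above $p$ split in $F$;
\item $F_w\cong K$ for some place $w$ of $F$.
\end{enumerate}
To obtain $F$, start from a totally real field $F_1$ having $K$ as a completion, and an imaginary quadratic field $F_0$ in which $p$ splits. Let $F^+$ be a totally real quadratic extension of $F_1$ that is split above $p$ and has the same completions as $F_0F_1$ at the finite places ramified in $F_0F_1/F_1$. Then take $F=F_0F^+$.

By (i), there is a unitary group $\GG$ in $n$ variables for $F/F^+$ that is compact at infinity and quasi-split at all finite places. Let $v$ be the place of $F^+$ below $w$. We identify $\GG(F^+_v)$ with $G$ by means of $w$. We use the following results. Our Galois representations are the twists by $\varepsilon^{n-1}$ of those in \cite{EGH13}.

\begin{enumerate}[label=(\Alph*)]
\item (\cite[Thm.~7.2.1]{EGH13}) Let $\tau$ be an automorphic representation of $\GG$ over $\Qpbar\cong\mathbb{C}$ that is trivial at infinity. There is a continuous semisimple $r_\tau:G_F\to\GL_n(\Qpbar)$, potentially semistable above $p$ with Hodge--Tate weights $0,\ldots,n-1$ at every embedding. At each finite place $x$ of $F$ split over $F^+$, including those above $p$, its semisimplified Weil--Deligne representation is that of $\tau_x\otimes|\det|^{(n-1)/2}$.
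\item (\cite[Thm.~5.4]{Lab11}) Every conjugate self-dual cuspidal automorphic representation of $\GL_n(\AA_F)$ that is regular algebraic of weight $0$ is a weak base change of such a $\tau$.
\item (\cite[Lemma~A.2.5]{BLGGT14}) Let $F'$ be a CM field whose places above $p$ are split over the maximal totally real subfield, and write $\mathrm{c}$ for complex conjugation. Prescribe a de Rham character of $G_{F'_x}$ for one place $x$ in each conjugate pair above $p$. Then there is a continuous character $\psi:G_{F'}\to\Qpbar^\times$ with $\psi\psi^{\mathrm{c}}=\varepsilon^{n-1}$ that agrees with the prescribed characters on inertia.
\end{enumerate}

Let $U^v\subseteq\GG(\AA_{F^+}^{\infty,v})$ be a compact open subgroup whose projection to some place is torsion-free. We put
\begin{equation}\label{Eq S}
\cY\eqdef\GG(F^+)\backslash\GG(\AA_{F^+}^\infty)/U^v,\qquad S(R)\eqdef C^\infty(\cY,R)
\end{equation}
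for any ring $R$. Each compact open subgroup $P$ of $G$ acts freely on $\cY$ with finitely many orbits, so $S(R)|_P$ is a finite direct sum of copies of $C^\infty(P,R)$. In particular, $S(\FF)$ is admissible, and it is injective as a smooth representation of $P$.

\begin{lemma}\label{Lem induction}
Let $f\geq2$ and $a\in(\ZZ/(q-1))^n$. There is a $\tau$ as in (A) such that $r_\tau|_{G_K}$ satisfies the conditions of Definition \ref{Def liftable} with $b=b(a)$ and $c=a$.
\end{lemma}

\begin{proof}
For $\kappa:K\hookrightarrow\Qpbar$, let $\lambda_\kappa$ be the composite of $\kappa$ with a Lubin--Tate character of $G_K$. It is crystalline, with Hodge--Tate weight $1$ at $\kappa$ and $0$ elsewhere. If $\kappa$ induces $\sigma_0^{p^m}$ on $\Fq$, then $\lambda_\kappa$ reduces to $\omega^{p^m}$ on inertia. For $1\leq i\leq n$, put
\[
\psi_i\eqdef\widetilde{\omega}^{a_i}\prod_\kappa\lambda_\kappa^{h_{i,\kappa}},\qquad h_{i,\kappa}\eqdef\begin{cases}i-1&\text{if}~\kappa~\text{induces}~\sigma_0^{p^{f-2}}\\n-i&\text{otherwise.}\end{cases}
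\]
Each embedding of $\Fq$ is induced by $e$ embeddings of $K$. So by \eqref{Eq b}, the representation $\bigoplus_i\psi_i$ satisfies the required conditions, and this remains true after unramified twists of the $\psi_i$.

Let $F'$ be the composite of $F$ with a totally real cyclic extension of $\QQ$ of degree $n$, linearly disjoint from $F$, in which $p$ splits completely. Choose one place of $F$ in each conjugate pair above $p$, including $w$, and number the $n$ places of $F'$ above it. At the $i$-th place we prescribe the character $\psi_i$ if the chosen place is $w$, and $\varepsilon^{i-1}$ otherwise. Let $\psi$ be given by (C), and put $r\eqdef\Ind_{G_{F'}}^{G_F}\psi$. We may assume that $r$ is unramified outside $p$, after replacing $F^+$ by a totally real finite extension that is totally split above $p$ and linearly disjoint from $F'$ (\cite[Lemma~4.1.2]{CHT08}).

We have $r^{\mathrm{c}}\cong r^\vee\otimes\varepsilon^{n-1}$, and $r$ has Hodge--Tate weights $0,\ldots,n-1$ at every embedding of $F$. In particular, the conjugates of $\psi$ under $\Gal(F'/F)$ are distinct. By automorphic induction (\cite[Ch.~3, \S6]{AC89}), $r$ comes from a conjugate self-dual cuspidal representation of $\GL_n(\AA_F)$ that is regular algebraic of weight $0$. By (B), $r\cong r_\tau$ for some $\tau$. Finally, $r|_{G_K}$ is a direct sum of unramified twists of the $\psi_i$, because $w$ splits completely in $F'$.
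\end{proof}

Fix $\tau$ as in Lemma \ref{Lem induction}, and take $U^v$ small enough to fix a nonzero vector of $\tau$. Consider the spherical Hecke operators at the places split in $F$, outside a sufficiently large finite set. We define $\Pi(a)\subseteq S(\FF)$ to be their generalized eigenspace for the reduction of the system of eigenvalues of $\tau$.

\begin{proposition}\label{Prop global}
Let $f\geq2$ and $a\in(\ZZ/(q-1))^n$.
\begin{enumerate}
\item $\Pi(a)$ is admissible, and is injective as a smooth representation of $\GL_n(\OK)$.
\item $\Pi(a)[a]\neq0$.
\item If $\Pi(a)[c]\neq0$, then $b(a)$ is $c$-liftable.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) holds because $\Pi(a)$ is a direct summand of $S(\FF)$.

Since $I$ acts freely on $\cY$, the $\widetilde{\chi}_c$-eigenspace of $I$ in $S(\Zpbar)$ is finite free over $\Zpbar$, with reduction $S(\FF)[c]$. Hence $\Pi(a)[c]\neq0$ if and only if there is an automorphic representation $\tau'$ contributing to $S(\Qpbar)$, with Hecke eigenvalues congruent to those of $\tau$, such that $\tau'_w|_I$ contains $\widetilde{\chi}_c$. By the theory of level zero types (\cite{Mor99}), the last condition says that $\tau'_w$ is a subquotient of a principal series induced from a character extending $\widetilde{\chi}_c$. By (A), this is equivalent to $r_{\tau'}|_{G_K}$ having inertial type $\bigoplus_i\widetilde{\omega}^{c_i}$.

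Taking $\tau'=\tau$ gives (ii). For (iii), the Chebotarev and Brauer--Nesbitt theorems show that $r_{\tau'}$ and $r_\tau$ have the same semisimplified reduction. So $r_{\tau'}|_{G_K}$ satisfies the conditions of Definition \ref{Def liftable} for $b(a)$ and $c$.
\end{proof}

\section{The main theorem on \texorpdfstring{$M(a,z)$}{M(a,z)}}\label{Sec proof}

In this section, we apply the criterion of \S\ref{Sec Hecke} to $\Pi(a)$.

\begin{proof}[Proof of Theorem \ref{Thm main}]
Let $c'$ be a permutation of some $a^{(i,i')}$. By Proposition \ref{Prop elimination}, $b(a)$ is not $c'$-liftable, so $\Pi(a)[c']=0$ by Proposition \ref{Prop global}(iii). In view of Proposition \ref{Prop global}(i), we can apply Proposition \ref{Prop criterion}: the operators $T_{s_0},\ldots,T_{s_{n-1}}$ kill $\Pi(a)[a]$. This space is nonzero by Proposition \ref{Prop global}(ii), and Lemma \ref{Lem vector} provides $\pi$. By adjunction we get $M(a,z)\otimes_{\cH}\bX\neq0$. The last assertion of the theorem follows from the right exactness of the tensor product.
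\end{proof}

\appendix
\section*{Appendix}

\section{Proof of Theorem \ref{Thm Qp}}\label{Sec app}

Throughout this appendix we take $K=\Qp$, $\varpi=p$ and $n=3$, we let $a$ be regular, and we define $r_0,r_1,r_2$ by \eqref{Eq rl}. The vanishing assertion is proved by a local computation. It says that a coefficient system of the kind studied in \cite{RS85} has no $H_0$ on the building, and it may be compared with the non-existence of codistances in $p$-adic buildings (\cite{MVM09}). The existence assertion then follows by counting dimensions.

Write $x_{ij}(t)$ for the elementary matrices. Let $G_1$ and $G_2$ be the copies of $\SL_2(\Zp)$ in rows $1,2$ and in rows $2,3$, and let $G_0\eqdef\gamma G_1\gamma^{-1}$. The element $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ of $G_0$ is $x_{31}(p)$. For $0\leq m\leq p-1$, we say that a vector \emph{has weight $m$ at $l$} if it is the image of $X^m$ under a $G_l$-equivariant map from $\Sym^m$. The representation $\Ind_I^{P_l}\chi_a$ has length two. Its socle is the image of the intertwining operator, and its cosocle is a twist of $\Sym^{r_l}$. Hence for $v\in\pi[a]$,
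\begin{equation}\label{Eq weight}
vT_{s_l}=0\iff v~\text{has weight}~r_l~\text{at}~l.
\end{equation}

Let $N\eqdef x_{21}(\Zp)x_{31}(\Zp)$. Then $\FF[\![N]\!]=\FF[\![Z_1,Z_2]\!]$, with $Z_1\eqdef x_{21}(1)-1$ and $Z_2\eqdef x_{31}(1)-1$. Let $\fn$ be its maximal ideal. The group $G_2$ normalizes $N$, and $\fn^d/\fn^{d+1}\cong\Sym^d$ with highest weight vector $Z_1^d$. For an $\FF[\![N]\!]$-module $V$, we put $\gr^dV\eqdef\fn^dV/\fn^{d+1}V$.

\begin{lemma}\label{Lem nilpotent}
Let $v$ be a vector in a smooth representation of $G$, and $V$ the representation of $NG_2$ that it generates. Suppose that $v$ has weight $k$ at $2$ and that $Z_1^{m+1}v=0$, where $k+m\leq p-2$. Then $\fn^{k+m+1}V=0$.
\end{lemma}

\begin{proof}
Write $x_{32}(t)v=\sum_{j=0}^kt^jv_j$. The $v_j$ span the $G_2$-representation generated by $v$, so they generate $V$ over $\FF[\![N]\!]$. Conjugation by $x_{32}(t)$ sends $x_{21}(1)$ to $x_{21}(1)x_{31}(t)$. Therefore
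\[
(Z_1+tZ_2)^{m+1}\sum_{j=0}^kt^jv_j=0\quad\text{in}~\gr^{m+1}V,~\text{for all}~t\in\Fp.
\]
This polynomial in $t$ has degree at most $d\eqdef k+m+1\leq p-1$, so its coefficients vanish. Multiplying the coefficient of $t^j$ by $Z_1^j$ and using induction on $j$, we get $Z_1^{m+1+j}v_j=0$ in $\gr V$. Hence $Z_1^d$ kills $\gr^0V$. As $\Sym^d$ is irreducible under $G_2$, it follows that $\gr^dV=0$. Since $V$ is finite-dimensional, Nakayama's lemma gives $\fn^dV=0$.
\end{proof}

\begin{lemma}\label{Lem lower}
Let $l\neq l'$ with $r_l+r_{l'}\leq p-2$. Suppose that $v\in\pi[a]$ has weight $r_l$ at $l$ and weight $r_{l'}$ at $l'$. Let $v^-$ be the image of $X^{r_l-1}Y$ under the corresponding $G_l$-equivariant map. Then $v^-$ has weight $r_{l'}+1$ at $l'$.
\end{lemma}

\begin{proof}
Using conjugation by $\gamma$ and the outer automorphism that preserves $I$ and exchanges $G_1$ and $G_2$, we may assume $(l,l')=(1,2)$. Let $V$ be generated by $v$ under $NG_2$. We have $Z_1^{r_1+1}v=0$, so $\fn^{p-1}V=0$ by Lemma \ref{Lem nilpotent}.

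For $t\in\Fp^\times$, the element $\diag(\widetilde{t}^{\,-1},1,1)$ commutes with $G_2$, preserves $V$, and acts on $\gr^dV$ by $t^{d-a_1}$. These characters are distinct for $0\leq d\leq p-2$. So the $t^{d-a_1}$-eigenspace $V_d$ lies in $\fn^dV$ and maps isomorphically and $G_2$-equivariantly onto $\gr^dV$. The image of $X^{r_1-d}Y^d$ lies in $V_d$. Thus $v^-\in V_1$, and $Z_1v\equiv r_1v^-$ modulo $\fn^2V$. It follows that $v^-$ is the image of a multiple of $X\otimes X^{r_2}$ under a $G_2$-equivariant map $\Sym^1\otimes\Sym^{r_2}\to V_1$. That tensor generates $\Sym^{r_2+1}$, since $r_2+1\leq p-1$.
\end{proof}

\begin{proposition}\label{Prop vanishing}
Suppose that $p\geq11$ and $r_0+r_1+r_2=p-1$. Let $\pi$ be a smooth representation of $G$. If $v\in\pi[a]$ is killed by $T_{s_0},T_{s_1},T_{s_2}$, then $v=0$.
\end{proposition}

\begin{proof}
After translating $v$ by a power of $\gamma$, we may assume $r_0\geq3$. By \eqref{Eq weight}, we can define $v^-$ as in Lemma \ref{Lem lower} with $l=0$. It has weight $r_1+1$ at $1$ and weight $r_2+1$ at $2$. In particular, $Z_1^{r_1+2}v^-=0$. Since $(r_1+1)+(r_2+1)=p+1-r_0\leq p-2$, Lemma \ref{Lem nilpotent} gives $Z_2^pv^-=0$. On the other hand, $Z_2^p=x_{31}(p)-1$, and this element of $\FF[G_0]$ sends $X^{r_0-1}Y$ to $X^{r_0}$. Hence $v=Z_2^pv^-=0$.
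\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm Qp}]
If $r_0+r_1+r_2=p-1$, we apply Proposition \ref{Prop vanishing} to $\pi=M(a,z)\otimes_{\cH}\bX$ and its natural generator, and obtain $\pi=0$.

Suppose that $r_0+r_1+r_2=2(p-1)$. The integers attached to $-a$ by \eqref{Eq rl} are $k_l\eqdef p-1-r_l$, and their sum is $p-1$. Let $S=S(\FF)$ be as in \eqref{Eq S}, and put $m\eqdef|\cY/I|$. For a compact open subgroup $P\supseteq I$ and a finite-dimensional smooth representation $\sigma$ of $P$, we have
\begin{equation}\label{Eq dim}
\dim\Hom_P(\sigma,S)=\frac{m\dim\sigma}{[P:I]}.
\end{equation}
The $m$-dimensional spaces $S[a]$ and $S[-a]$ are dual under $(\phi,\phi')\mapsto\sum_{\cY/I}\phi\phi'$. Let $B_l\subseteq S[a]$ and $A_l\subseteq S[-a]$ be the kernels of $T_{s_l}$. By \eqref{Eq weight} and \eqref{Eq dim},
\[
\dim B_l=\frac{m(r_l+1)}{p+1},\qquad\dim A_l=\frac{m(k_l+1)}{p+1}.
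\]
For $\phi\in B_l$ and $\phi'\in A_l$, the product $\phi\phi'$ is $I$-invariant and has weight $p-1$ at $l$. As $\Sym^{p-1}$ has no nonzero invariant vector, $\sum_{g\in P_l/I}g(\phi\phi')=0$. Thus $B_l$ is orthogonal to $A_l$, and comparing dimensions gives $B_l=A_l^\perp$.

For $l\neq l'$, the parahoric subgroup generated by $P_l$ and $P_{l'}$ has reductive quotient $\GL_3(\Fp)$, and $I$ has index $(p+1)(p^2+p+1)$ in it. Consider its irreducible representation whose $I_1$-invariants carry $\chi_{-a}$. A highest weight vector has weight $k_l$ at $l$ and weight $k_{l'}$ at $l'$. Since $k_l+k_{l'}\leq p-2$, the dimension is given by Weyl's formula. So \eqref{Eq dim} yields
\[
\dim(A_l\cap A_{l'})\geq\frac{m(k_l+1)(k_{l'}+1)(k_l+k_{l'}+2)}{2(p+1)(p^2+p+1)}.
\]
Using $k_0+k_1+k_2=p-1$, one finds
\[
\sum_{l<l'}(k_l+1)(k_{l'}+1)(k_l+k_{l'}+2)=2(p^2+p+1)+\sum_{l<l'}k_lk_{l'}(k_l+k_{l'}).
\]
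By Proposition \ref{Prop vanishing} we have $A_0\cap A_1\cap A_2=0$, so that $(A_0+A_1)\cap A_2$ contains the direct sum of $A_0\cap A_2$ and $A_1\cap A_2$. We conclude that
\begin{align*}
\dim(B_0\cap B_1\cap B_2)&=m-\dim(A_0+A_1+A_2)\\
&\geq m-\sum_l\dim A_l+\sum_{l<l'}\dim(A_l\cap A_{l'})\\
&\geq\frac{m\sum_{l<l'}k_lk_{l'}(k_l+k_{l'})}{2(p+1)(p^2+p+1)}>0.
\end{align*}
Lemma \ref{Lem vector} now applies to $S$.
\end{proof}

\end{document}
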